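\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Alt}{\mathfrak A_4}
\newcommand{\fie}{\varphi}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\numberwithin{equation}{section}

\title{Chern numbers of simply connected spin surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a simply connected complex surface of general type whose canonical class is divisible by $2$. By Rokhlin's theorem its invariants satisfy $K^2\equiv 8\chi \pmod{16}$. Among the pairs $(\chi,K^2)$ of positive integers subject to this congruence:
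\begin{itemize}
\item[--] we determine exactly which ones occur when $K^2<3\chi-10$;
\item[--] we show that all those with $3\chi-10\le K^2\le 4\chi-12$ occur;
\item[--] we show that all those with $3\chi-10\le K^2\le 9\chi-1353$ and $\chi\ge 6000$ occur.
\end{itemize}
This solves the geography problem for spin surfaces, apart from finitely many pairs and a strip of bounded width along the Bogomolov--Miyaoka--Yau line. It follows that the connected sum of $k$ copies of $S^2\times S^2$ is homeomorphic to a complex projective surface for every odd $k\ge 2705$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be a \emph{spin surface}, by which we mean a smooth simply connected complex projective surface of general type such that $K_S$ is divisible by $2$ in $\Pic(S)$. Such a surface is minimal, so $\chi:=\chi(\OO_S)$ and $K^2:=K_S^2$ satisfy $2\chi-6\le K^2\le 9\chi$. Moreover the signature $K^2-8\chi$ is divisible by $16$, by Rokhlin's theorem. We call a pair $(\chi,K^2)$ of positive integers \emph{admissible} if $K^2\equiv 8\chi\pmod{16}$. The geography problem for spin surfaces asks which admissible pairs occur. By Freedman's theorem \cite{Fr}, this amounts to finding the homeomorphism types of spin surfaces.

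The problem was taken up by Persson, Peters and Xiao \cite{PPX}. They discovered that there are gaps: a spin surface with $K^2<3\chi-15$ lies on one of the lines $K^2=2\chi-6$ and $3K^2=8\chi-32$. They also realized the admissible pairs in a wide region of negative signature whose lower boundary has slope $16/5$, while between the slopes $3$ and $16/5$ their examples are subject to an additional congruence. For surfaces with $2$-divisible canonical class in this range see also Konno \cite{Ko1,Ko2}.

In non-negative signature the general results concern only the ratio $K^2/\chi$. The examples of \cite{PPX} reach $8.76$, and Roulleau and Urz\'ua \cite{RU} proved that the ratios are dense up to $9$. These results do not say whether a given pair occurs. For symplectic $4$-manifolds, where fibre sums are available, much more is known (see \cite{Pk,BH} and the recent paper \cite{FHP}), but those methods do not produce complex surfaces.

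Here we solve the problem, apart from finitely many pairs and a strip of bounded width along the line $K^2=9\chi$. The answer changes at the Castelnuovo line $K^2=3\chi-10$:
\begin{itemize}
\item on the five lines $3\chi-15\le K^2\le 3\chi-11$, an admissible pair occurs if and only if $\chi+K^2/8\equiv2\pmod 4$, \emph{with exactly two exceptions};
\item every admissible pair with $3\chi-10\le K^2\le 4\chi-12$ occurs;
\item if $\chi\ge6000$, every admissible pair with $3\chi-10\le K^2\le 9\chi-1353$ occurs.
\end{itemize}

A square root of $K_S$ restricts to a theta characteristic on the fibres of any fibration of $S$. Below the Castelnuovo line the relevant fibrations are hyperelliptic of small genus, and this leaves very little freedom for the singular fibres. Above it we use non-hyperelliptic constructions. The main one gives pencils of curves of genus $37$ with five types of singular fibres, all compatible with a spin structure. Fibres of one type do not change $9\chi-K^2$, and the others allow us to kill the fundamental group and to reach every admissible residue class.

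The local model for this construction is Hirzebruch's configuration of four elliptic curves \cite{Hi}, which also underlies \cite{RU}. Instead of covers of growing degree we use a fixed group, with ramification indices $4$ and $2$ chosen according to the proportionality principle of \cite{BHH}. Varying the base of a fibration of high slope is an idea of Sommese \cite{So}, and finite quotients with isolated fixed points have been used to obtain small fundamental groups, for instance, in \cite{Ke,Ba}. The precise statements and a plan of the proof are in \S\ref{sec: results}.

We have not tried to optimize the constants $1353$ and $6000$. The first one cannot be replaced by $0$, since surfaces with $K^2=9\chi$ are ball quotients. We do not know exactly which pairs occur in the remaining strip.

\subsection{Notation and conventions}
We work over $\C$. An admissible pair \emph{occurs} if it is the pair of invariants of a spin surface. Linear and numerical equivalence are denoted by $\sim$ and $\equiv$, and the topological Euler number by $e(\cdot)$. A divisor class and its pull-back to a blow-up are denoted by the same letter. We set $\zeta:=e^{2\pi i/3}$. The alternating group on four letters is $\Alt$, and $V\cong(\Z/2)^2$ is its normal subgroup of order $4$.

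\section{Preliminaries}

\subsection{Numerical invariants}
To an admissible pair we attach the integers
\[
x:=\frac{K^2}{8},\qquad \gamma:=\frac{3x+4-\chi}{2}.
\]
They determine the pair, and we have the following equivalences:
\begin{equation}\label{eq: dictionary}
\begin{aligned}
K^2\ge 2\chi-6&\iff x\ge 1-2\gamma, & 3K^2=8\chi-32&\iff\gamma=0,\\
K^2\ge 3\chi-15&\iff x\le 6\gamma+3, & K^2\ge 3\chi-10&\iff x\le6\gamma-2,\\
K^2\le 4\chi-12&\iff x\ge2\gamma-1, & \chi+x\equiv 2\ (\mathrm{mod}\ 4)&\iff \gamma\text{ is odd}.
\end{aligned}
\end{equation}
A smooth projective surface with $2$-divisible canonical class contains no $(-1)$-curve, so it is of general type as soon as $K^2>0$ and $\chi>1$. This applies to all the surfaces that we use to realize admissible pairs.

\subsection{Fundamental groups and double covers}
We need the following special cases of two results of Nori.

\begin{thm}[{\cite[Lemma 1.5, Proposition 3.27]{No}}]\label{thm: nori}
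Let $W$ be a smooth projective surface.
\begin{enumerate}
\item Let $W\to\pp^1$ be a fibration with connected general fibre $F$. If every fibre has a component of multiplicity $1$, then $\pi_1(F)\to\pi_1(W)$ is surjective.
\item Let $B_1\subset W$ be a smooth irreducible curve with $B_1^2>0$, and let $B_0$ be a possibly empty curve meeting $B_1$ transversally. Then the kernel of $\pi_1(W\setminus(B_0\cup B_1))\to\pi_1(W\setminus B_0)$ is abelian.
\end{enumerate}
\end{thm}

Let $B\in|2\delta|$ be a curve with at most nodes on a smooth projective surface $W$, and let $S$ be the minimal resolution of the corresponding double cover. Then $K_S$ is the pull-back of $K_W+\delta$, and \cite[V.22]{BHPV}
\begin{equation}\label{eq: double}
K_S^2=2(K_W+\delta)^2,\qquad \chi(\OO_S)=2\chi(\OO_W)+\tfrac12\delta(K_W+\delta).
\end{equation}

\begin{lem}\label{lem: sc}
Assume that $B=B_0+B_1$, with $B_0$ and $B_1$ as in Theorem \ref{thm: nori}, (ii), and that $W\setminus B_0$ is simply connected. Then $S$ is simply connected.
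\end{lem}
\begin{proof}
The group $\pi_1(W\setminus B)$ is abelian and is normally generated by a meridian $\mu$ of $B_1$, so it is generated by $\mu$. The fundamental group of the preimage of $W\setminus B$ is therefore generated by $\mu^2$, and it surjects onto $\pi_1(S)$. Since $\mu^2$ is a meridian of the curve lying over $B_1$, it is trivial in $S$.
\end{proof}

\subsection{Abelian covers}\label{ssec: abelian}
We recall some facts from \cite{Pa}. Let $X\to W$ be a Galois cover with abelian group $G$, where $W$ is a smooth surface and $X$ is normal. For an irreducible curve $A\subset W$, let $\mu_A\in G$ be the monodromy around $A$ and let $e_A$ be its order. If we blow up a point $w\in W$ and normalize the pulled back cover, the monodromy around the exceptional curve is $\sum_A\operatorname{mult}_w(A)\mu_A$.

Assume that the branch divisor has simple normal crossings. Then the stabilizer of a point over $w$ is generated by the $\mu_A$ with $w\in A$. If $\langle\mu_A\rangle\cap\langle\mu_{A'}\rangle=0$ whenever two branch curves $A\ne A'$ meet, then $X$ is smooth, and $K_X$ is the pull-back of $K_W+\sum_A(1-1/e_A)A$.

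\section{Statement of the results}\label{sec: results}

\begin{thm}\label{thm: main}
Let $(\chi,K^2)$ be an admissible pair.
\begin{enumerate}
\item If $K^2<3\chi-10$, the pair occurs if and only if one of the following holds:
\begin{itemize}
\item[(a)] $K^2=2\chi-6$;
\item[(b)] $3K^2=8\chi-32$;
\item[(c)] $K^2\ge3\chi-15$ and $\chi+K^2/8\equiv2\pmod4$;
\item[(d)] $(\chi,K^2)=(33,88)$ or $(36,96)$.
\end{itemize}
\item If $3\chi-10\le K^2\le4\chi-12$, the pair occurs.
\item If $\frac{32}{5}\chi+1040\le K^2\le 9\chi-1353$, the pair occurs.
\item If $\chi\ge6000$ and $3\chi-10\le K^2\le9\chi-1353$, the pair occurs.
\end{enumerate}
\end{thm}

The necessity of the conditions in (i) is Proposition \ref{prop: necessary}, and their sufficiency is Proposition \ref{prop: low}. Claim (ii) is Proposition \ref{prop: elliptic}. Claim (iii) rests on the construction of \S\ref{sec: BMY}, which is summarized in Proposition \ref{prop: high}. For large $\chi$ the region between (ii) and (iii) is filled by Proposition \ref{prop: middle}. The proofs of (iii) and (iv) are completed in \S\ref{sec: end}.

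In particular, there is no restriction on the homeomorphism type once the signature is fixed and $\chi$ is large.

\begin{cor}\label{cor: signature}
Let $\sigma$ be a multiple of $16$. For every integer
\[
\chi\ge\max\{1353+\sigma,\ 650-5\sigma/8\}
\]
there is a spin surface $S$ with signature $\sigma$ and $\chi(\OO_S)=\chi$. In particular, for every odd $k\ge2705$ the connected sum of $k$ copies of $S^2\times S^2$ is homeomorphic to a complex projective surface.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm: main}, (iii) to the pair $(\chi,8\chi+\sigma)$. If $\sigma=0$, the intersection form of $S$ is even with $b^+=b^-=2\chi-1$, and the last claim follows from \cite{Fr}.
\end{proof}

\begin{remark}
For $K^2<3\chi-15$, claim (i) is due to Persson, Peters and Xiao \cite{PPX}. Our argument treats the whole region $K^2<3\chi-10$ at once.
\end{remark}

\section{Restrictions below the Castelnuovo line}

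By \eqref{eq: dictionary}, the ``only if'' part of Theorem \ref{thm: main}, (i) follows from the next statement.

\begin{prop}\label{prop: necessary}
Let $S$ be a spin surface with $x\ge6\gamma-1$. Then one of the following holds:
\begin{itemize}
\item[(a)] $x=1-2\gamma$;
\item[(b)] $\gamma=0$;
\item[(c)] $\gamma$ is odd and $x\le6\gamma+3$;
\item[(d)] $\gamma=2$ and $x\le12$.
\end{itemize}
\end{prop}

We first transfer the problem to a rational surface.

\begin{lem}\label{lem: quotient}
In the assumptions of Proposition \ref{prop: necessary}, there are a smooth rational surface $W$, a divisor $D$ and a smooth curve $Z$ on $W$, possibly empty or disconnected, such that $N:=2D+Z$ is nef and:
\begin{enumerate}
\item $N^2=4x$ and $N(N+2K_W)=8\gamma-8$;
\item $h^0(D)\ge x+2-\gamma\ge2$;
\item $2(K_W+D+Z)A=3NA$ for every component $A$ of $Z$;
\item there is no $(-1)$-curve $E$ with $NE=ZE=0$.
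\end{enumerate}
\end{lem}
\begin{proof}
Write $K_S=2L$. Since $K^2<3p_g-7$, the canonical map of $S$ has degree $2$ onto a birationally ruled surface \cite[Th\'eor\`eme 5.5]{Be}. Let $\iota$ be the corresponding involution. The quotient $W:=S/\iota$ is rational, because $q(S)=0$.

As $\Pic(S)$ has no torsion, $\iota^*L\cong L$, and we can lift $\iota$ to an involution of $L$. The induced action on $L^{\otimes2}$ is trivial over the fixed points, and it differs from the natural action on $\omega_S$ at most by a global sign. Hence $\det d\iota$ takes the same value at all fixed points (cf. \cite[Proposition 8.46]{AB}). If the fixed locus were finite, $W$ would be of general type. So the fixed locus is a smooth curve, $W$ is smooth, and $\pi\colon S\to W$ is branched on a smooth curve $B\in|2\delta|$. The divisor $N:=K_W+\delta$ is nef, and (i) follows from \eqref{eq: double}.

Let $\pi_*L=\OO_W(D_+)\oplus\OO_W(D_-)$ be the decomposition into eigensheaves. The map $\pi^*\OO_W(D_\pm)\to L$ vanishes, simply, exactly along the fixed curves over which $\iota$ acts on $L$ by $\mp1$. If $Z_\pm$ is the image of these curves, then $B=Z_++Z_-$ and $N\sim2D_\pm+Z_\pm$. Adding the two relations gives $D_++D_-\sim K_W$. By Serre duality and Riemann--Roch,
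\[
h^0(D_+)+h^0(D_-)\ge\chi(D_+)=\tfrac12\chi(L)=\tfrac12(\chi-x)=x+2-\gamma .
\]
This number is at least $2$, since $\gamma\le(x+1)/6$. As $K_W$ is not effective, only one of $D_\pm$ is effective. We call it $D$ and let $Z$ be the corresponding curve, so that (ii) holds.

For a component $A$ of $Z$ we have $ZA=BA=2(N-K_W)A$. Together with $2D+Z\sim N$, this gives (iii).

Finally, a $(-1)$-curve $E$ with $NE=ZE=0$ is disjoint from $Z$ and satisfies $DE=0$. Contracting it preserves (i), (ii) and (iii), so after finitely many contractions (iv) holds too.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: necessary}]
Let $W$, $D$, $Z$, $N$ be as in Lemma \ref{lem: quotient}. As in \cite{Re}, we look for a ruling of small degree. We have $N(N+3K_W)=12\gamma-2x-12<0$, so $N+3K_W$ is not pseudo-effective. Since $N$ is nef, the cone theorem gives a $K_W$-negative extremal ray on which $N+3K_W$ is negative. If the ray is spanned by a $(-1)$-curve, we contract it. The image of $N$ is again nef, and the image of $N+3K_W$ is again not pseudo-effective. Iterating, we arrive either at $\pp^2$, or at a ruling whose fibre $f$ satisfies $1\le Nf\le5$.
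\medskip

\noindent\underline{Step 1: the case of $\pp^2$.}
Here $N\sim a\ell-\sum m_iE_i$, where $\ell$ is the class of a line, the $E_i$ are the total transforms of the exceptional curves, $1\le a\le8$ and $0\le m_i\le2$. If $\nu$ is the number of indices with $m_i=1$, Lemma \ref{lem: quotient}, (i) gives
\[
8\gamma=(a-2)(a-4)+\nu,\qquad 4x\le a^2-\nu .
\]
Thus $\gamma\ge0$. Moreover $32\gamma-4\le4x+8\gamma\le2a^2-6a+8\le88$, so $\gamma\le2$. If $\gamma=2$, then $a\le7$ and $x\le12$. If $\gamma=1$, then $a\le6$ and $x\le9$. Hence (b), (c) or (d) holds.
\medskip

From now on $W$ has a ruling with $n:=Nf\in\{1,\dots,5\}$. A reducible fibre contains either two $(-1)$-curves or a multiple one, hence a $(-1)$-curve $E$ with $NE\le n/2$. So we can contract $W$ to a $\pp^1$-bundle $W_0$ in such a way that $N\sim N_0-\sum_{i=1}^k m_iE_i$, with $N_0\in\Pic(W_0)$ and $0\le m_i\le n/2$. Since $2N_0+nK_{W_0}$ is a multiple of $f$, we have $(2N+nK_W)^2=-\sum(n-2m_i)^2$. Using $K_W^2=8-k$ and Lemma \ref{lem: quotient}, (i), this becomes
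\begin{equation}\label{eq: ruling}
(4-2n)x+4n\gamma+2n(n-2)=\sum m_i(n-m_i)\ge0 .
\end{equation}

\noindent\underline{Step 2: $n=1,4,5$.}
If $n=1$, all the $m_i$ vanish and \eqref{eq: ruling} gives (a). If $n=4$ we get $x\le4\gamma+4$, and if $n=5$ we get $x\le\frac{10}{3}\gamma+5$. In both cases the assumption $x\ge6\gamma-1$ gives $\gamma\le2$, and Noether's inequality $x\ge1-2\gamma$ gives $\gamma\ge0$. Moreover $x\le8$ for $\gamma=1$ and $x\le12$ for $\gamma=2$. Hence (b), (c) or (d) holds.
\medskip

\noindent\underline{Step 3: if $n=2,3$, then $Df=1$.}
Since $n=2Df+Zf$ and $D$ is effective, the only other possibility is $Df=0$. In that case $Zf=n$ and $D\sim sf+R$, where $R\ge0$ is contained in fibres and $s=h^0(D)-1\ge x+1-\gamma\ge1$. If $A$ is a horizontal component of $Z$, Lemma \ref{lem: quotient}, (iii) gives
\[
3NA=2(2g(A)-2)+2DA\ge 2s\,Af-4\ge2(s-2)Af .
\]
As $N$ is nef, it follows that $3NZ\ge2n(s-2)$, and
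\[
12x=6ND+3NZ\ge n(8s-4)\ge16s-8\ge16x+8-16\gamma .
\]
So $x\le4\gamma-2$, which is incompatible with $x\ge\max\{1,6\gamma-1\}$.
\medskip

\noindent\underline{Step 4: $n=2,3$.}
Set $M:=K_W+D+Z$. By Step 3, $Zf=n-2$ and $Mf=n-3$. We claim that $MA\ge0$ for every component $A$ of a reducible fibre. If $A\subset Z$, this follows from Lemma \ref{lem: quotient}, (iii). Otherwise $2MA=2K_WA+NA+ZA$, with $K_WA\ge-1$ and $NA,ZA\ge0$. This even number can be negative only if $A$ is a $(-1)$-curve with $NA=ZA=0$, which is excluded by Lemma \ref{lem: quotient}, (iv).

If $n=2$, then $Mf=-1$, so there are no reducible fibres and \eqref{eq: ruling} gives $\gamma=0$.

If $n=3$, then \eqref{eq: ruling} gives $x\le6\gamma+3$. Since $Mf=0$, the claim shows that $MA=0$ for all components $A$ of fibres. Hence $M\sim bf$ for an integer $b$. The curve $Z$ consists of a section $\Gamma$ and of vertical components. By Lemma \ref{lem: quotient}, (iii), $N$ has degree $0$ on the latter and $3N\Gamma=2b$. In particular $N\Gamma$ is even. Finally
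\[
8\gamma-8=N(2M-Z)=6b-N\Gamma=8N\Gamma,
\]
so $\gamma$ is odd and (c) holds.
\end{proof}

\section{Some double covers}

The method of adjusting the invariants of a double cover through singular points of the branch curve is due to Persson \cite{Pe}, and was applied to spin surfaces in \cite{PPX}.

\subsection{Below the Castelnuovo line}
The examples in this subsection are of a classical kind (cf. \cite{PPX}). We include them in order to cover all values of $\chi$.

\begin{prop}\label{prop: low}
The pairs listed in Theorem \ref{thm: main}, (i) occur.
\end{prop}
\begin{proof}
On the Hirzebruch surface $\F_k$, let $f$ be a fibre, let $\Gamma$ be a section with $\Gamma^2=-k$, and set $H:=\Gamma+kf$. In each case below the double cover is simply connected by Lemma \ref{lem: sc}, and its invariants are given by \eqref{eq: double}.

For (b) and (d), let $W$ be a toric del Pezzo surface and let $D$ be a nef and big divisor on $W$. Then $4D-2K_W$ is very ample. The double cover branched on a general member has canonical class the pull-back of $2D$, and it has $x=D^2$ and $\gamma=p_a(D)$. The divisors $D=H+bf$ on $\F_0$ and $\F_1$ give $\gamma=0$ and every $x\ge1$. The divisor of bidegree $(2,3)$ on $\F_0$ gives $(x,\gamma)=(12,2)$. Blowing up a point and subtracting the exceptional curve gives $(x,\gamma)=(11,2)$.

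For (a), take $W=\F_{4j}$ with $j\ge1$, $B_0=\Gamma$, and $B_1\in|5H|$ general. Then $K_W+\delta=\Gamma+(6j-2)f$. Its pull-back is divisible by $2$, because $\Gamma$ is a branch curve. We get $x=2j-1$ and $\gamma=1-j$.

For (c), write $\gamma=2j-1$ and $x=6\gamma+3-\nu$, where $j\ge1$ and $0\le\nu\le4$. Let $W$ be the blow-up of $\F_{4j}$ at $\nu$ points of a smooth curve of $|H|$, and let $E$ be the sum of the exceptional curves. The system $|H-E|$ contains a smooth rational curve of self-intersection $4j-\nu\ge0$, so it is free. Hence $9H-6E$ is free, and it is big. Take $B_0=\Gamma$ and $B_1\in|9H-6E|$ general. Then $K_W+\delta=3\Gamma+(14j-2)f-2E$, whose pull-back is again divisible by $2$. We get $x=12j-3-\nu$ and $\chi=32j-3-3\nu$, as required.
\end{proof}

\subsection{Double covers of elliptic surfaces}
The next surfaces have a pencil of curves of genus $3$, on which half the canonical class restricts to twice a point.

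\begin{prop}\label{prop: elliptic}
Every admissible pair with $3\chi-10\le K^2\le4\chi-12$ occurs.
\end{prop}
\begin{proof}
By \eqref{eq: dictionary}, $m:=x-2\gamma+2\ge1$ and $\nu:=6\gamma-2-x\ge0$. Note that $m+\nu=4\gamma$. Let $h\colon W\to\pp^1$ be the elliptic surface $z^2=y^3+\beta$, where $\beta$ is a binary form of degree $6m$ with simple roots. Let $F$ be a fibre and let $O$ be the zero section. Then $W$ is smooth and simply connected, $\chi(\OO_W)=m$, $K_W=(m-2)F$ and $O^2=-m$. All singular fibres are cuspidal cubics.

The group $\pi_1(W\setminus O)$ is normally generated by a meridian of $O$. We can choose this meridian inside $F_0\setminus O$, where $F_0$ is a cuspidal fibre. As $F_0\setminus O$ is contractible, $W\setminus O$ is simply connected.

The divisor $3O$ is $h$-very ample and $h_*\OO_W(3O)=\OO\oplus\OO(-2m)\oplus\OO(-3m)$. So $|3O+(3m+\nu)F|$ is free, with self-intersection $9m+6\nu>0$. Let $B_1$ be a general member and let $B_0=O$. By Lemma \ref{lem: sc}, the resolved double cover $S$ branched on $B_0+B_1$ is simply connected. We have
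\[
\delta=2O+(m+2\gamma)F,\qquad K_W+\delta=2\bigl(O+(m+\gamma-1)F\bigr).
\]
Hence $K_S$ is divisible by $2$. By \eqref{eq: double}, $K_S^2=8(m+2\gamma-2)=8x$ and $\chi(\OO_S)=3m+4\gamma-2=\chi$.
\end{proof}

\subsection{Double covers of conic bundles}

\begin{prop}\label{prop: middle}
Every admissible pair with $13x\ge6\chi+392$ and $7x\le6\chi-1488$ occurs.
\end{prop}
\begin{proof}
\underline{Step 1: choice of the parameters.}
We claim that there are integers $k,b,\nu_1,\nu_2$, with $0\le\nu_1\le3$ and $0\le\nu_2\le8$, such that
\begin{equation}\label{eq: middle}
x=12k-\nu_1-4\nu_2,\qquad \chi=14k+6b+2-3\nu_1-10\nu_2 .
\end{equation}
The first equation can be solved with $\nu_2\le2$. The number $\chi-14k-2+3\nu_1+10\nu_2$ is then even, because $\chi\equiv x\equiv\nu_1\pmod2$. Replacing $(k,\nu_2)$ by $(k+1,\nu_2+3)$ increases it by $16$, so after at most two such moves it is divisible by $6$. This proves the claim.

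Set $m:=2k+2-b$. From \eqref{eq: middle} and the assumptions we get
\begin{align*}
36(b-3\nu_1-5\nu_2)&=6\chi-7x-12-97\nu_1-148\nu_2>0,\\
36(m-\nu_1-\nu_2)&=13x-6\chi+84-41\nu_1-44\nu_2>0.
\end{align*}

\noindent\underline{Step 2: the construction.}
Let $(y,t)$ be affine coordinates on $\pp^1\times\pp^1$. Choose polynomials $g_1(t),g_2(t)$ of degrees $\nu_1,\nu_2$ such that $g_1g_2$ has simple roots. Let $J_i$ be the ideal sheaf of the finite scheme $y=g_i^2=0$. The sheaves $J_i(1,2\nu_i)$ and $J_1J_2(1,2\nu_1+2\nu_2)$ are globally generated. By Step 1, so are
\[
J_1J_2(2,2m)\qquad\text{and}\qquad J_1^3J_2^5(14,2b).
\]
A general section of the first sheaf defines a smooth curve. Let $Y$ be the double cover branched on it. This is a conic bundle over $\pp^1$, hence a rational surface. Over each point $(0,t_0)$ with $g_i(t_0)=0$ there is one point of $Y$. There $Y$ has local coordinates $(\xi,t-t_0)$ such that $J_i\OO_Y=(\xi^2,(t-t_0)^2)$.

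Let $W$ be the blow-up of $Y$ at these points, and let $E_i$ be the sum of the $\nu_i$ exceptional curves over the roots of $g_i$. Then $J_i\OO_W=\OO_W(-2E_i)$. Denote by $(d_1,d_2)$ the pull-back to $W$ of the class of that bidegree, and set $\delta:=(7,b)-3E_1-5E_2$. The system $|2\delta|$ is free, and $(2\delta)^2=112b-36\nu_1-100\nu_2>0$. By Lemma \ref{lem: sc}, the double cover $S$ branched on a general member is simply connected. Since
\[
K_W+\delta=(6,2k)-2E_1-4E_2,
\]
the class $K_S$ is divisible by $2$, and \eqref{eq: double} gives the invariants \eqref{eq: middle}.
\end{proof}

\section{Surfaces close to the Bogomolov--Miyaoka--Yau line}\label{sec: BMY}

The whole section is devoted to the proof of the following result.

\begin{prop}\label{prop: high}
Let $n,a,v,q$ be integers such that
\begin{equation}\label{eq: conditions}
q\ge0,\quad v\ge1,\quad n\ge2q+34,\quad 0\le a\le n,\quad n+2a+3v\equiv0\pmod8 .
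\end{equation}
Then there is a spin surface with
\begin{equation}\label{eq: high}
\chi=8n+a+15v+126q+184,\qquad x=9n+a+12v+108q+144 .
\end{equation}
\end{prop}

We construct a $(\Z/4\times V)$-cover $X$ of a blow-up of a product $C\times E$, where $E$ is an elliptic curve. The surface $S$ is the resolution of the quotient of $X$ by an automorphism of order $3$.

\subsection{A curve of genus $4$}
Let $E$ be the projective closure of the cubic $P^3+Q^3=1$. For $j\in\Z/3$, let $\infty_j\in E$ be the point at infinity of the line $P+\zeta^jQ=0$. The function $P+\zeta^jQ$ has a double zero at $\infty_j$ and simple poles at the other two points at infinity. The function $r:=-P/Q$ has degree $3$. It is totally ramified at $\infty_j$, where it takes the value $\zeta^j$, and it is unramified elsewhere.

The automorphism $\psi(P,Q):=(P,\zeta Q)$ fixes exactly the three points with $Q=0$, and $\psi^*r=\zeta^{-1}r$.

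Let $D\to E$ be the smooth $V$-cover defined by
\[
u_j^2=P+\zeta^jQ\quad(j\in\Z/3),\qquad u_0u_1u_2=1 .
\]
It is branched exactly at the points $\infty_j$. The monodromy at $\infty_j$ is the involution $\sigma_j$ that fixes $u_j$ and changes the sign of the other two variables. So $D$ is connected of genus $4$. The automorphism $\psi$ lifts to $D$ by $\psi^*u_j=u_{j+1}$, and together with $V$ it generates a group $\Alt$. The map $D\to D/\Alt=E/\psi\cong\pp^1$ has four branch points, with indices $3,3,3,2$.

\subsection{The base curve}
We say that a rational function $\rho\in\C(t)$ of degree $3n$ \emph{has type $(n,p,q)$} if:
\begin{itemize}
\item all the zeros of $\rho-1$ have order $3$;
\item $\rho$ has $3p$ simple zeros and $3q$ double poles;
\item all the other zeros and poles of $\rho$ have order $3$.
\end{itemize}

\begin{lem}\label{lem: rho}
If $q\ge0$ and $n\ge2q+34$, there is a function of type $(n,2q+5,q)$.
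\end{lem}
\begin{proof}
We first show that the set of types is closed under addition. Given two functions, let their monodromy permutations act on disjoint sets. Over each of $0,1,\infty$ take the product of the two permutations, and keep all the other branch points separate. Then add two new branch points, both with the same transposition, which exchanges an element of the first set with one of the second. Riemann's existence theorem gives a connected cover of $\pp^1$, which has genus $0$ by the Hurwitz formula.

The function $1+t^3/(t^3+1)^2$ has type $(2,2,1)$. Next, identify the quotient of $\C/\Z[\zeta]$ by $\langle\zeta\rangle$ with $\pp^1$, so that the three fixed points map to $0,1,\infty$ and the origin maps to $0$. For $k\ge1$, multiplication by $k(1-\zeta)$ is \'etale of degree $3k^2$ and sends the three fixed points to the origin. Hence it induces a function of type $(k^2,1,0)$.

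The lemma follows, because every integer $\ge34$, and so $n-2q$, is a sum of five positive squares \cite[Chapter 6]{Gr}.
\end{proof}

From now on $n,a,v,q$ satisfy \eqref{eq: conditions}, $p:=2q+5$, and $\rho$ is a function of type $(n,p,q)$. Let $C\to\pp^1$ be the smooth cyclic triple cover $\fie^3=\rho$. We denote again by $\psi$ its automorphism with $\psi^*\fie=\zeta^{-1}\fie$. The branch points are the simple zeros and the double poles of $\rho$, so
\[
2g(C)-2=6(p+q-1).
\]
The function $\fie$ has degree $3n$. At a ramification point it has order $1$ or $-2$. As both numbers are $\equiv1\pmod3$, such a point has a local coordinate $s$ with
\begin{equation}\label{eq: s}
\psi^*s=\zeta^{-1}s .
\end{equation}

Divide the $n$ points of $\rho^{-1}(1)$ into $n-a$ points \emph{of type} I and $a$ points \emph{of type} II. Choose also $v$ points \emph{of type} III outside $\rho^{-1}\{0,1,\infty\}$. Each of these points has three preimages in $C$, to which we give the same type. At a point $c\in C$ of type I or II we have $\fie(c)=\zeta^j$ for some $j=j(c)$, and $\fie-\zeta^j$ vanishes to order $3$.

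\begin{lem}\label{lem: twists}
In the above set-up:
\begin{enumerate}
\item there is a connected $\Alt$-cover $\tilde C\to\pp^1$ with $\tilde C/V=C$, on which $\psi\in\Alt$ lifts the automorphism $\psi$ of $C$, such that $\tilde C\to C$ is branched exactly at the points $c$ of type \textup{II}, with monodromy $\sigma_{j(c)}$;
\item there is $\lambda\in\C(t)^*$ such that, for $c\in C$, the integer
\[
o(c):=\ord_c\lambda+\min\{0,\ord_c\fie\}
\]
is congruent modulo $8$ to $2$ if $c$ has type \textup{II}, to $3$ if $c$ has type \textup{III}, and to $0$ otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We prescribe the monodromy along a standard system of loops. A loop around a point of type II singles out a point $c\in C$ over it, and we send the loop to $\sigma_{j(c)}$. The monodromy at $\psi(c)$ and $\psi^2(c)$ is then the required one, because $j(\psi(c))=j(c)-1$ and $\psi(\infty_j)=\infty_{j-1}$. The loop around a branch point of $C\to\pp^1$ may be sent to any element of a prescribed non-trivial coset of $V$, and all such elements have order $3$. There are more than two of these loops. We choose the first two elements so that they generate $\Alt$, and the last one so that the product of all the monodromies is trivial.

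(ii) Since $3$ is invertible modulo $8$, the conditions amount to prescribing the class modulo $8$ of $l_t:=\ord_t\lambda$ for every $t\in\pp^1$. Choose integers $l_t$ in these classes, almost all zero. Summing the congruences over $c\in C$ gives
\[
3\sum l_t-3n\equiv 6a+9v\pmod 8 .
\]
By \eqref{eq: conditions}, $\sum l_t$ is divisible by $8$. Changing one $l_t$ by a multiple of $8$, we may assume that $\sum l_t=0$, and then $\lambda$ exists.
\end{proof}

\subsection{The abelian cover}
On $C\times E$ consider the curves
\[
F_c:=\{c\}\times E,\qquad H_j:=C\times\{\infty_j\},\qquad H:=H_0+H_1+H_2,\qquad\Gamma:=\{\fie=r\}.
\]
If $c$ has type I or II, there are local coordinates $(s,w)$ at $(c,\infty_{j(c)})$ in which $F_c$, $H$, $\Gamma$ have equations $s=0$, $w=0$, $w^3=s^3$. Away from these points, $\Gamma+H$ is \'etale over $C$. The function $\Phi:=\lambda\cdot(P+\fie Q)$ is invariant under the diagonal action of $\psi$, and
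\begin{equation}\label{eq: Phi}
\operatorname{div}\Phi=\Gamma-H+\sum_c o(c)F_c .
\end{equation}

Let $W$ be the blow-up of $C\times E$ at the following points:
\begin{itemize}
\item the point $(c,\infty_{j(c)})$, for every $c$ of type I or II;
\item the six points of $F_c\cap(\Gamma+H)$, for every $c$ of type III.
\end{itemize}
Let $Y:=(\tilde C\times D)/V$, where $V$ acts diagonally. This is a $V$-cover of $C\times E$, with monodromy $\sigma_j$ around $H_j$ and $\sigma_{j(c)}$ around the fibres $F_c$ of type II. We define $X$ to be the normalization of $W$ in
\[
\C(Y)(z),\qquad z^4=\Phi .
\]
Then $X\to W$ is a cover with group $G:=\Z/4\times V$. The first component of the monodromy $\mu_A$ is the class of $\ord_A\Phi$. The monodromies around $\Gamma$ and the $H_j$ generate $G$, so the general fibre $F$ of $X\to C$ is connected. It has $e(F)=-16\cdot6\cdot\frac34=-72$.

Choose a rational $1$-form $\theta$ on $C$ whose divisor is even, for instance the square of a rational section of a theta characteristic. Let $\eta\neq0$ be a regular $1$-form on $E$. For an irreducible curve $A\subset W$, let $\kappa_A$ be the order of $\theta\wedge\eta$ along $A$. From \eqref{eq: Phi}, Lemma \ref{lem: twists} and \S\ref{ssec: abelian} we obtain the following table. Curves on $C\times E$ stand for their strict transforms, and $j=j(c)$ for types I and II.
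\[
\begin{array}{l|c|c|c|c}
A&\ord_A\Phi \bmod 8&\mu_A&e_A&\kappa_A\\ \hline
\text{a component of }\Gamma&1&(1,0)&4&\text{even}\\
H_j&-1&(-1,\sigma_j)&4&\text{even}\\ \hline
\text{type I: }F_c&0&0&1&\text{even}\\
\text{type I: exceptional curve}&2&(2,\sigma_j)&2&\text{odd}\\ \hline
\text{type II: }F_c&2&(2,\sigma_j)&2&\text{even}\\
\text{type II: exceptional curve}&4&0&1&\text{odd}\\ \hline
\text{type III: }F_c&3&(-1,0)&4&\text{even}\\
\text{type III: exceptional, meeting }\Gamma&4&0&1&\text{odd}\\
\text{type III: exceptional, meeting }H_j&2&(2,\sigma_j)&2&\text{odd}\\ \hline
\text{any other curve}&0&0&1&\text{even}
\end{array}
\]

\begin{lem}\label{lem: X}
The surface $X$ is smooth and $K_X$ is divisible by $2$.
\end{lem}
\begin{proof}
The branch divisor has simple normal crossings, and two branch curves with the same index $e_A$ are disjoint. If $e_A=4$, the involution in $\langle\mu_A\rangle$ is $(2,0)$, which is different from all the $(2,\sigma_j)$. So $X$ is smooth by \S\ref{ssec: abelian}.

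The order of the rational $2$-form $z\,\theta\wedge\eta$ along a curve of $X$ lying over $A$ is
\[
e_A\bigl(\kappa_A+1+\tfrac14\ord_A\Phi\bigr)-1 .
\]
This number is even in every row of the table.
\end{proof}

\begin{lem}\label{lem: invariants X}
In the above set-up:
\begin{enumerate}
\item the map $X\to C$ is smooth outside the fibres of types \textup{I, II, III}, and each of these fibres has a component of multiplicity $1$;
\item a fibre of type \textup{III} is supported on a copy of $D$ and $18$ disjoint smooth rational curves, each meeting it at one point;
\item $K_X^2=3\bigl(72n+8a+96v+288(p+q-1)\bigr)$;
\item $e(X)=3\bigl(24n+4a+84v+144(p+q-1)\bigr)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Outside these fibres the branch divisor is \'etale over $C$. Moreover the fibres of $W\to C$ are reduced, and each has a component with $e_A=1$.

(ii) The cover $z^4=\Phi$ is totally ramified along $F_c$, so the curve over $F_c$ maps isomorphically onto the fibre of $Y\to C$, which is $D$. A component of the preimage of an exceptional curve is a cover of $\pp^1$ branched at most at the two points on $F_c$ and on $\Gamma+H$. So it is rational and has a single point over $F_c$. The stabilizer of that point has order $4$ for the three exceptional curves meeting $\Gamma$, and order $8$ for the other three. Hence there are $3\cdot4+3\cdot2=18$ components.

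(iii) By \eqref{eq: Phi}, $\Gamma\equiv H+3nF_c$ on $C\times E$. Let $\mathcal E_1$ and $\mathcal E_2$ be the sums of the $3(n-a)$ exceptional curves of type I and of the $3a$ exceptional curves of type II. Let $\mathcal E_3$ be the sum of the $9v$ exceptional curves of type III that meet $\Gamma$. In terms of the pull-backs of $H$ and $F_c$, the table gives
\[
K_W+\sum_A\Bigl(1-\frac1{e_A}\Bigr)A\equiv\tfrac32H+kF_c-\tfrac32\mathcal E_1-\tfrac52\mathcal E_2-\tfrac12\mathcal E_3,
\]
where $k=\frac94n+\frac32a+\frac94v+6(p+q-1)$. Since $H^2=0$ and $HF_c=3$, we get
\[
K_X^2=16\Bigl(9k-\tfrac{27}4(n-a)-\tfrac{75}4a-\tfrac94v\Bigr),
\]
which is the stated value.

(iv) A fibre of $W\to C$ of type I or II consists of an elliptic curve and a rational curve meeting at one point. The elliptic curve meets $H$ at two further points, and the rational curve meets $\Gamma+H$ at four further points. Counting preimages over the five resulting strata, the Euler numbers of the fibres of $X$ are
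\begin{align*}
\text{type I:}&\quad -3\cdot16+2\cdot4+8-3\cdot8+4\cdot2=-48,\\
\text{type II:}&\quad -3\cdot8+2\cdot2+8-3\cdot16+4\cdot4=-44 .
\end{align*}
By (ii), a fibre of type III has Euler number $-6+18=12$. Hence
\[
e(X)=-72\,e(C)+3\bigl(24(n-a)+28a+84v\bigr).\qedhere
\]
\end{proof}

\subsection{The quotient}
The diagonal action of $\Alt$ on $\tilde C\times D$ induces an action of $\Alt/V=\langle\psi\rangle$ on $Y$. As $\Phi$ and the centre of the blow-up $W\to C\times E$ are invariant, setting $\psi^*z=z$ defines an automorphism $\psi$ of $X$ of order $3$.

\begin{lem}\label{lem: fixed}
The automorphism $\psi$ has $36p+9q$ fixed points on $X$, and at each of them its eigenvalues are $\zeta$ and $\zeta^{-1}$. Every fixed point of $\psi$ on $Y$ is the image of a fixed point on $X$.
\end{lem}
\begin{proof}
The fixed points on $W$ are the points $(c,y)$, where $c$ is a ramification point of $C\to\pp^1$ and $Q(y)=0$. There $(s,Q)$ are local coordinates, with eigenvalues $(\zeta^{-1},\zeta)$ by \eqref{eq: s}.

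Over such a point $Y\to C\times E$ is \'etale. Fix $\tilde c\in\tilde C$ over $c$. The points of $Y$ over $(c,y)$ are the classes of the pairs $(\tilde c,\tilde y)$, with $\tilde y\in D$ over $y$. Such a class is fixed by $\psi$ if and only if $\tilde c$ and $\tilde y$ have the same stabilizer in $\Alt$. The stabilizers of the four points $\tilde y$ are the four subgroups of order $3$. So there is exactly one fixed point of $Y$ over $(c,y)$.

Near this point $X$ is given by $z_1^4=s^{-o(c)}\Phi$, where $z_1:=s^{-o(c)/4}z$. We have $\psi^*z_1=\zeta^{o(c)/4}z_1$, and $\ord_c\lambda$ is divisible by $3$.

If $c$ lies over a simple zero of $\rho$, then $s^{-o(c)}\Phi$ is a unit and $o(c)\equiv0\pmod3$. So $z_1$ is invariant, and we get four fixed points at which $X\to W$ is \'etale.

If $c$ lies over a double pole, then $s^{-o(c)}\Phi$ is a unit times $Q+P/\fie$, and $o(c)\equiv1\pmod3$. We get one fixed point, with local coordinates $(s,z_1)$ and $\psi^*z_1=\zeta z_1$.

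In total there are $3p\cdot3\cdot4+3q\cdot3$ fixed points.
\end{proof}

By Lemma \ref{lem: fixed}, the singularities of $\bar X:=X/\psi$ are $36p+9q$ rational double points of type $A_2$. Let $S\to\bar X$ be the minimal resolution.

\begin{lem}\label{lem: S}
The class $K_S$ is divisible by $2$, and $S$ has the invariants \eqref{eq: high}.
\end{lem}
\begin{proof}
Both $K_X$ and $K_S$ are pull-backs of the Cartier divisor $K_{\bar X}$. By Lemma \ref{lem: X} we can write $K_X=2L$. Taking norms gives $3K_{\bar X}=2\operatorname{Nm}(L)$ in $\Pic(\bar X)$, so $K_{\bar X}$ and $K_S$ are divisible by $2$.

We have $K_S^2=\frac13K_X^2$ and $e(S)=\frac13e(X)+\frac83(36p+9q)$. Lemma \ref{lem: invariants X} and Noether's formula give
\[
x=9n+a+12v+36(p+q-1),\qquad \chi=8n+a+15v+44p+38q-36 .
\]
Substituting $p=2q+5$ we obtain \eqref{eq: high}.
\end{proof}

\subsection{The fundamental group}
We start with a property of the curve $D$.

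\begin{lem}\label{lem: group}
The group $\pi_1(D)$ is normally generated by the loops $\alpha^{-1}\cdot h(\alpha)$, where $h\in\Alt$ has order $3$ and $\alpha$ is a path whose endpoints are fixed by $h$.
\end{lem}
\begin{proof}
The lifts of the elements of $\Alt$ to the universal cover of $D$ form the Fuchsian group
\[
T=\langle\tau_1,\tau_2,\tau_3\mid\tau_1^3=\tau_2^3=\tau_3^3=(\tau_1\tau_2\tau_3)^2=1\rangle,
\]
and $T/\pi_1(D)=\Alt$. Let $\tau,\tau'\in T$ be elements of order $3$ with the same image $h\in\Alt$, and let $w,w'$ be their fixed points. A path from $w$ to $w'$ projects to a path $\alpha$ as in the statement. The loop $\alpha^{-1}\cdot h(\alpha)$ lifts to a path from $w'$ to $\tau w'=\tau\tau'^{-1}w'$, so it represents the conjugacy class of $\tau\tau'^{-1}$. Let $T_0\subset\pi_1(D)$ be the subgroup generated by all these elements $\tau\tau'^{-1}$. It is normal in $T$, and it suffices to show that $T/T_0$ has order $12$.

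The images of $\tau_1,\tau_2,\tau_3$ in $\Alt/V\cong\Z/3$ are non-trivial and have trivial product, so they are equal. Hence their images in $\Alt$ lie in one coset $\mathcal C$ of $V$, which is a conjugacy class with four elements. For $h\in\mathcal C$, the elements of order $3$ of $T$ lying over $h$ have a common image $[h]\in T/T_0$. The four elements $[h]$ generate $T/T_0$, and $[h][k][h]^{-1}=[hkh^{-1}]$.

If $h\ne k$ are in $\mathcal C$, then $\mathcal C=\{h,k,hkh^{-1},h^{-1}kh\}$ and $hkh^{-1}=k^{-1}hk$. So $[h]$ and $[k]$ generate $T/T_0$, which is therefore a quotient of
\[
\langle g_1,g_2\mid g_1^3=1,\ g_1g_2g_1=g_2g_1g_2\rangle\cong \mathrm{SL}_2(\Z/3),
\]
a group of order $24$ (see \cite{CM}). The only involution of $\mathrm{SL}_2(\Z/3)$ is central. On the other hand, $\tau_1\tau_2\tau_3$ gives an involution of $T/T_0$ whose image in $\Alt$ is not central. Hence $T/T_0$ is a proper quotient, and since it surjects onto $\Alt$ it has order $12$.
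\end{proof}

\begin{lem}\label{lem: pi1}
The surface $S$ is simply connected.
\end{lem}
\begin{proof}
Every fibre of $S\to C/\psi=\pp^1$ has a component of multiplicity $1$. Outside the branch points of $C\to\pp^1$ this follows from Lemma \ref{lem: invariants X}, (i). Over a branch point, the local coordinate $s^3$ vanishes to orders $1$ and $2$ along the two exceptional curves of each $A_2$ point. By Theorem \ref{thm: nori}, (i), the fundamental group of a general fibre surjects onto $\pi_1(S)=\pi_1(\bar X)$.

Let $U\subset\tilde C$ be the complement of the points lying over points of type I, II or III. Then $X\times_CU\to U$ is a smooth family of curves $X_u$, and it maps to $\bar X$. Since $Y\times_CU=U\times D$, it also maps to $D$. So we have homomorphisms
\[
i_u\colon\pi_1(X_u)\to\pi_1(\bar X),\qquad b_u\colon\pi_1(X_u)\to\pi_1(D).
\]
The family is topologically locally trivial and $U$ is connected. Hence parallel transport identifies these pairs of homomorphisms for different $u$, up to conjugation. In particular every $i_u$ is surjective. Also $b_u$ is surjective, because $X_u\to D$ is a cyclic cover with points of total ramification. The normal subgroup $R:=b_u(\ker i_u)$ of $\pi_1(D)$ does not depend on $u$.
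\medskip

\noindent\underline{Step 1: $\pi_1(S)\cong\pi_1(D)/R$.}
It is enough to show that $\ker b_u\subset\ker i_u$ for one $u$. Since $v\ge1$, there is a point of type III in $C$. Let $X'\subset X$ be the preimage of a small disc around it. Over this disc $Y$ is a product, so $X'$ maps to $D$. As $X'$ retracts onto its central fibre, Lemma \ref{lem: invariants X}, (ii) shows that $\pi_1(X')\to\pi_1(D)$ is an isomorphism. For $u$ over the disc, both $i_u$ and $b_u$ factor through $\pi_1(X')$, and the inclusion follows.
\medskip

\noindent\underline{Step 2: $R=\pi_1(D)$.}
Let $h$ and $\alpha$ be as in Lemma \ref{lem: group}. The subgroups of order $3$ of $\Alt$ are conjugate, so there is $u\in U$ with stabilizer $\langle h\rangle$. Then $X_u$ is a $\psi$-invariant fibre of $X$, and a generator $\psi'$ of $\langle\psi\rangle$ acts on it as a lift of $h$. By Lemma \ref{lem: fixed}, the endpoints of $\alpha$ are images of fixed points of $\psi'$. Since $b_u$ is surjective, these fixed points are joined by a path $\tilde\alpha$ in $X_u$ whose image is homotopic to $\alpha$ relative to the endpoints.

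The paths $\tilde\alpha$ and $\psi'(\tilde\alpha)$ have the same image in $\bar X$, so $\tilde\alpha^{-1}\cdot\psi'(\tilde\alpha)\in\ker i_u$. Thus $\alpha^{-1}\cdot h(\alpha)\in R$, and we conclude by Lemma \ref{lem: group}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: high}]
Combine Lemmas \ref{lem: S} and \ref{lem: pi1}.
\end{proof}

\section{Proof of Theorem \ref{thm: main}, (iii) and (iv)}\label{sec: end}

\begin{proof}[Proof of Theorem \ref{thm: main}, (iii)]
Set $\Delta:=9\chi-8x$ and $m:=(x-\chi)/2\in\Z$. The assumptions read
\[
\Delta\ge1353,\qquad 26m+\Delta=5x-4\chi\ge650,
\]
and the equations \eqref{eq: high} are equivalent to
\begin{equation}\label{eq: solve}
\Delta=a+39v+270q+504,\qquad 2m=n-3v-18q-40 .
\end{equation}
Choose $q\in\{0,1,2,3\}$ with $q\equiv\Delta+m\pmod4$. Then $\Delta-270q-504\ge39$, so the first equation has a solution with $v\ge1$ and $0\le a\le38$. Define $n$ by the second equation. We check the remaining conditions in \eqref{eq: conditions}.

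Eliminating $n$ and $a$ by means of \eqref{eq: solve}, we find
\[
n+2a+3v=2m+2\Delta-72v-522q-968\equiv2(m+\Delta-q)\equiv0\pmod8 .
\]
Eliminating $v$, we find
\[
13n=26m+\Delta+16-36q-a\ge650+16-108-38=520 .
\]
So $n\ge40$, and therefore $n\ge2q+34$ and $n\ge a$. The pair occurs by Proposition \ref{prop: high}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}, (iv)]
By (ii) and (iii) we may assume that $2x\ge\chi-2$ and $5x\le4\chi+649$. Since $\chi\ge6000$, we get
\[
13x\ge\tfrac{13}2(\chi-2)\ge6\chi+392,\qquad 7x\le\tfrac75(4\chi+649)\le6\chi-1488 .
\]
The pair occurs by Proposition \ref{prop: middle}.
\end{proof}

\end{document}
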